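\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Minimal surfaces in Cartan-Hadamard manifolds]{An isoperimetric inequality for minimal surfaces in Cartan-Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the area of a compact oriented surface in a Cartan-Hadamard manifold in terms of its mean curvature and the angles between its boundary and the chords of its boundary. The codimension and the topology are unrestricted, and equality holds exactly for flat convex domains. It follows that orientable minimal surfaces satisfy $|\partial \Sigma|^2 \geq 3\pi \, |\Sigma|$, and that closed orientable surfaces satisfy the Hoffman-Spruck isoperimetric inequality with the Euclidean constant $4\pi$.
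\end{abstract}

\maketitle

\section{Introduction}

The Euclidean isoperimetric inequality has recently been extended in two directions: to minimal submanifolds of Euclidean space, and to domains in Cartan-Hadamard manifolds (that is, complete, simply connected manifolds of nonpositive sectional curvature). One expects that it also holds for minimal submanifolds of Cartan-Hadamard manifolds. This is open even for surfaces. The purpose of this paper is to prove a sharp area bound for surfaces in this setting, and to deduce an isoperimetric inequality from it.

Let $M$ be a Cartan-Hadamard manifold, let $\Sigma$ be a nonempty compact oriented surface (possibly with boundary $\partial \Sigma$), and let $F: \Sigma \to M$ be a smooth isometric immersion. We put $r(x,y) = d(F(x),F(y))$, and we denote by $\tau$ the positively oriented unit tangent vector to $\partial \Sigma$. For $x,y \in \partial \Sigma$ with $r(x,y)>0$, we define angles $\alpha,\beta \in [-\frac{\pi}{2},\frac{\pi}{2}]$ by
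\[\sin \alpha = d_x r(\tau(x)), \qquad \sin \beta = -d_y r(\tau(y)).\]
These angles are defined almost everywhere on $\partial \Sigma \times \partial \Sigma$.

\begin{theorem}
\label{main}
Let $\Sigma$ be a compact oriented surface immersed in a Cartan-Hadamard manifold of any dimension, with mean curvature vector $H$. Then
\[4\pi \, |\Sigma| \leq \Big ( |\partial \Sigma| + \int_\Sigma |H| \Big )^2 + \int_{\partial \Sigma \times \partial \Sigma} k(\alpha,\beta),\]
where
\[k(\alpha,\beta) = 3 \sin \alpha \sin \beta - \alpha \sin \beta - \beta \sin \alpha - (1-\cos \alpha)(1-\cos \beta).\]
\end{theorem}

For a round disk, the angle $\alpha=\beta$ is uniformly distributed and the integral of $k$ vanishes. In general, we have $k \leq \frac{1}{3}$. This leads to the following result.

\begin{corollary}
\label{isoperimetric}
Let $\Sigma$ be a compact orientable surface immersed in a Cartan-Hadamard manifold. Then
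\[4\pi \, |\Sigma| \leq \Big ( |\partial \Sigma| + \int_\Sigma |H| \Big )^2 + \frac{1}{3} \, |\partial \Sigma|^2.\]
In particular, $|\partial \Sigma|^2 \geq 3\pi \, |\Sigma|$ if $\Sigma$ is minimal, and $(\int_\Sigma |H|)^2 \geq 4\pi \, |\Sigma|$ if $\Sigma$ is closed. Moreover, every nonnegative smooth function $f$ on $\Sigma$ satisfies
\[\int_\Sigma (|\nabla f| + f \, |H|) + \int_{\partial \Sigma} f \geq \sqrt{3\pi} \, \Big ( \int_\Sigma f^2 \Big )^{\frac{1}{2}}.\]
\end{corollary}

The extremal surfaces in Theorem \ref{main} can be described completely:

\begin{theorem}
\label{equality.case}
Equality holds in Theorem \ref{main} if and only if $\Sigma$ is isometric to a convex domain in $\mathbb{R}^2$ and $F$ is a totally geodesic embedding.
\end{theorem}

Corollary \ref{isoperimetric} falls short of the conjecture. The expected constant for minimal surfaces is $4\pi$, and we obtain $3\pi$. Our proof also needs an orientation, and is restricted to two-dimensional submanifolds.

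The inequality $|\partial \Sigma|^2 \geq 4\pi \, |\Sigma|$ goes back to Carleman \cite{Carleman} for minimal disks in Euclidean space, and to Weil \cite{Weil} for disks of nonpositive curvature. Choe \cite{Choe1} proved it for minimal surfaces in Cartan-Hadamard manifolds with one or two boundary components. For minimal surfaces in Euclidean space with arbitrary boundary, Simon obtained the constant $2\pi$ (see \cite{Topping}, Section 4), and Ros and Stone obtained $2\sqrt{2} \, \pi$ (see \cite{Choe2}, \cite{Stone}). Simon's argument uses only radial vector fields, and so it carries over to Cartan-Hadamard manifolds. To our knowledge, $2\pi$ has been the best constant available in that generality.

In Euclidean space, the sharp inequality is now known in many cases. Brendle \cite{Brendle} established it for submanifolds of every dimension and of codimension at most $2$, and Han and Xu \cite{Han-Xu} extended his theorem to codimension at most $4$. Li, Wu, and Zhou \cite{Li-Wu-Zhou} settled the case of surfaces in every codimension. Impera, Rimoldi, and Veronelli \cite{IRV} obtained the Euclidean constant for submanifolds of hyperbolic space of codimension at most $4$. In a general Cartan-Hadamard manifold, Hoffman and Spruck \cite{Hoffman-Spruck} proved a Sobolev inequality for submanifolds with a non-sharp constant. The recent work on the Cartan-Hadamard conjecture (cf. \cite{Chen-Ghomi-Wang}, \cite{OpenAI}) gives the sharp constant for domains and for area-minimizing fillings. It does not cover minimal submanifolds which fail to minimize area.

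We prove Theorem \ref{main} by integrating a quadratic expression in the second derivatives of $r$ over $\Sigma \times \Sigma$. If $\Sigma$ is minimal, this expression is the complex Monge-Amp\`ere operator on $\Sigma \times \bar{\Sigma}$. It is nonnegative because the distance function is convex, and it has mass $4\pi \, |\Sigma|$ on the diagonal, much as in the theory of Grauert tubes (cf. \cite{Guillemin-Stenzel}, \cite{Lempert-Szoke}). The closest earlier argument is that of Li, Wu, and Zhou. They also recover the factor $2$ missing from Simon's estimate by adding an oriented term, namely the integral of $\sin \alpha \sin \beta$, which is related to the secant integral of Banchoff and Pohl \cite{Banchoff-Pohl}. Their proof relies on linear projections and constant vector fields, which are not available here.

\section{Proof of Theorem \ref{main}}

\label{proof.of.main.result}

We use three standard facts about a Cartan-Hadamard manifold $(M,g)$ (see \cite{Ballmann-Gromov-Schroeder}, Section 1). First, $d$ is convex on $M \times M$, and $d^2$ is smooth. Second, the Hessian of $\frac{1}{2} \, d(p,\cdot)^2$ is at least $g$ for each $p \in M$. Third, $\exp_p^{-1}: M \to T_p M$ is a $1$-Lipschitz diffeomorphism. For $x \in \Sigma$, we put
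\[v_x = \exp_{F(x)}^{-1} \circ F: \Sigma \to T_{F(x)} M.\]
Thus, $v_x$ is a $1$-Lipschitz immersion and $|v_x(y)| = r(x,y)$. We regard $T_x \Sigma$ as a subspace of $T_{F(x)} M$.

We write $\bar{\nabla}$ and $\bar{D}^2$ for the gradient and Hessian on $M$, and $\nabla$ for the gradient on $\Sigma$. The mean curvature vector is the trace of the second fundamental form. Let $\eta$ be the outward co-normal to $\partial \Sigma$, so that $\{\eta,\tau\}$ is positively oriented. Let $\lambda$ be the sum of the measure $|H| \, d\text{\rm vol}$ and the arclength measure on $\partial \Sigma$. Its total mass is
\[\Lambda = |\partial \Sigma| + \int_\Sigma |H|.\]
We define a unit vector $N$ at $\lambda$-almost every point by $N = \eta$ on $\partial \Sigma$ and $N = -H/|H|$ in the interior. By the divergence theorem,
\begin{equation}
\label{first.variation}
\int_\Sigma \big ( \psi \, \tr_\Sigma \bar{D}^2 h + \langle \nabla \psi,\nabla h \rangle \big ) = \int \psi \, \langle \bar{\nabla} h,N \rangle \, d\lambda
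\end{equation}
for all $\psi \in C^\infty(\Sigma)$ and $h \in C^\infty(M)$. In what follows, $dx$ and $dy$ denote the area measure on $\Sigma$.

Fix $\varepsilon>0$, and let $\varphi = \sqrt{d^2+\varepsilon^2}$. This is a smooth convex function on $M \times M$, and its gradient in each variable has length less than $1$. We use the same letter for its pull-back to $\Sigma \times \Sigma$. At a point $(x,y) \in \Sigma \times \Sigma$, we define
\begin{align*}
a &= \tr_{T_x \Sigma} \bar{D}_x^2 \varphi, & t &= \langle \bar{\nabla}_x \varphi,N(x) \rangle, \\
c &= \tr_{T_y \Sigma} \bar{D}_y^2 \varphi, & t' &= \langle \bar{\nabla}_y \varphi,N(y) \rangle.
\end{align*}
Interchanging $x$ and $y$ interchanges $a$ with $c$ and $t$ with $t'$. Let $B = d_x d_y \varphi$ denote the mixed second derivative. This is a bilinear form on $T_x \Sigma \times T_y \Sigma$, and $\det B$ denotes its determinant with respect to positively oriented orthonormal bases. Given such a basis $\{e_1,e_2\}$ of $T_x \Sigma$, we put $\varphi_i = d_x \varphi(e_i)$. For fixed $x$, this is a smooth function of the second variable, and
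\begin{equation}
\label{B}
\varphi_i = -\frac{\langle v_x,e_i \rangle}{\varphi}, \qquad |B|^2 = \sum_{i=1}^2 |\nabla_y \varphi_i|^2, \qquad \det B \, dy = d\varphi_1 \wedge d\varphi_2.
\end{equation}

\begin{lemma}
\label{positivity}
We have $ac - |B|^2 + 2 \det B \geq 4 \, (\det B)_+$ at each point in $\Sigma \times \Sigma$.
\end{lemma}

\textbf{Proof.}
Choose orthonormal bases $\{X_1,X_2\}$ of $T_x \Sigma$ and $\{Y_1,Y_2\}$ of $T_y \Sigma$ such that $B(X_i,Y_j) = \sigma_i \, \delta_{ij}$ with $\sigma_i \geq 0$. Since $\varphi$ is convex on $M \times M$, we have $\sigma_i^2 \leq \bar{D}_x^2 \varphi(X_i,X_i) \, \bar{D}_y^2 \varphi(Y_i,Y_i)$, and both factors are nonnegative. The Cauchy-Schwarz inequality gives $(\sigma_1+\sigma_2)^2 \leq ac$. Therefore, $ac - |B|^2 \geq 2\sigma_1\sigma_2 = 2 \, |\det B|$, and the assertion follows. \\

\begin{lemma}
\label{concentration}
We have $\liminf_{\varepsilon \to 0} \iint (\det B)_+ \, dx \, dy \geq \pi \, |\Sigma|$.
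\end{lemma}

\textbf{Proof.}
Fix an interior point $x$, and let $z \in T_x \Sigma$ denote normal coordinates on $\Sigma$ around $x$. As $\varepsilon \to 0$, we have $\varepsilon^{-1} \, v_x(\varepsilon z) \to z$ in $C^1_{\text{\rm loc}}$. By (\ref{B}), the maps $z \mapsto (\varphi_1,\varphi_2)(\varepsilon z)$ converge in $C^1_{\text{\rm loc}}$ to the map $z \mapsto -z/\sqrt{1+|z|^2}$. The Jacobian determinant of the latter is $(1+|z|^2)^{-2}$, which has integral $\pi$. Hence, $\liminf_{\varepsilon \to 0} \int (\det B)_+ \, dy \geq \pi$. We now integrate over $x$ and apply Fatou's lemma. \\

The next identity is the main point of the proof. Derivatives in $x$ commute with derivatives in $y$, so no curvature terms appear in it.

\begin{lemma}
\label{identity}
We have
\begin{align*}
\Lambda^2 &= \iint (ac-|B|^2) \, dx \, dy + 2 \iint (1-t) \, c \, d\lambda(x) \, dy \\
&\quad + \iint (1-t)(1-t') \, d\lambda(x) \, d\lambda(y).
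\end{align*}
\end{lemma}

\textbf{Proof.}
Applying (\ref{first.variation}) in the first variable with $\psi = c$ and $h = \varphi$, we obtain
\[\int ac \, dx = \int tc \, d\lambda(x) - \int \langle \nabla_x c,\nabla_x \varphi \rangle \, dx.\]
Next, we fix $x$ and apply (\ref{first.variation}) in the second variable with $\psi = h = \varphi_i$. Note that $\tr_{T_y \Sigma} \bar{D}_y^2 \varphi_i = d_x c(e_i)$ and $\langle \bar{\nabla}_y \varphi_i,N(y) \rangle = d_x t'(e_i)$. Summation over $i$ gives
\[\int \langle \nabla_x c,\nabla_x \varphi \rangle \, dy + \int |B|^2 \, dy = \int \langle \nabla_x t',\nabla_x \varphi \rangle \, d\lambda(y).\]
For fixed $y$, the function $t'$ is smooth in $x$. Applying (\ref{first.variation}) in the first variable with $\psi = t'$ and $h = \varphi$, we obtain
\[\int \langle \nabla_x t',\nabla_x \varphi \rangle \, dx = \int tt' \, d\lambda(x) - \int t'a \, dx.\]
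These three identities, together with the symmetry in $x$ and $y$, imply
\[\iint (ac-|B|^2) \, dx \, dy = 2 \iint tc \, d\lambda(x) \, dy - \iint tt' \, d\lambda(x) \, d\lambda(y).\]
Finally, (\ref{first.variation}) with $\psi=1$ gives $\int c \, dy = \int t' \, d\lambda(y)$. Consequently,
\[2 \iint c \, d\lambda(x) \, dy = \iint (t+t') \, d\lambda(x) \, d\lambda(y).\]
Since $t+t'-tt' = 1-(1-t)(1-t')$, the assertion follows. \\

We define smooth functions $\alpha_\varepsilon$ on $\partial \Sigma \times \Sigma$ and $\beta_\varepsilon$ on $\Sigma \times \partial \Sigma$, with values in $(-\frac{\pi}{2},\frac{\pi}{2})$, by
\[\sin \alpha_\varepsilon = d_x \varphi(\tau(x)), \qquad \sin \beta_\varepsilon = -d_y \varphi(\tau(y)).\]
Note that $\alpha_\varepsilon(y,x) = -\beta_\varepsilon(x,y)$. Since $\eta$ and $\tau$ are orthonormal, we have
\begin{equation}
\label{cosine}
t \leq \cos \alpha_\varepsilon \quad \text{\rm on $\partial \Sigma \times \Sigma$}, \qquad t' \leq \cos \beta_\varepsilon \quad \text{\rm on $\Sigma \times \partial \Sigma$}.
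\end{equation}

\begin{lemma}
\label{Stokes}
We have $2 \iint \det B \, dx \, dy = \int_{\partial \Sigma \times \partial \Sigma} \sin \alpha_\varepsilon \sin \beta_\varepsilon$.
\end{lemma}

\textbf{Proof.}
Let $s = d_y \varphi(\tau(y)) = -\sin \beta_\varepsilon$. For fixed $x$, (\ref{B}) and Stokes' theorem give
\[2 \int \det B \, dy = \int_{\partial \Sigma} (\varphi_1 \, d\varphi_2 - \varphi_2 \, d\varphi_1) = \int_{y \in \partial \Sigma} (d_x \varphi \wedge d_x s)(e_1,e_2).\]
For fixed $y \in \partial \Sigma$, Stokes' theorem in the first variable gives
\[\int_\Sigma d_x \varphi \wedge d_x s = -\int_{\partial \Sigma} s \, d_x \varphi = \int_{x \in \partial \Sigma} \sin \alpha_\varepsilon \sin \beta_\varepsilon.\]
The assertion follows from Fubini's theorem. \\

For $x \in \partial \Sigma$, we define a function $j$ of the second variable by $j \, dy = d_y \varphi \wedge d_y \alpha_\varepsilon$.

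\begin{lemma}
\label{Jacobian}
We have $|j| \leq \varphi^{-1}$ on $\partial \Sigma \times \Sigma$, and $c \geq \varphi^{-1}$ on $\Sigma \times \Sigma$. Moreover,
\[2 \int_{\partial \Sigma \times \Sigma} (1-\cos \alpha_\varepsilon) \, j = \int_{\partial \Sigma \times \partial \Sigma} \big [ (\alpha_\varepsilon - \sin \alpha_\varepsilon) \sin \beta_\varepsilon + (\beta_\varepsilon - \sin \beta_\varepsilon) \sin \alpha_\varepsilon \big ].\]
\end{lemma}

\textbf{Proof.}
We have $\varphi \, \bar{D}_y^2 \varphi + d_y \varphi \otimes d_y \varphi = \frac{1}{2} \, \bar{D}_y^2 d^2 \geq g$. Taking the trace over $T_y \Sigma$ gives $\varphi \, c \geq 2-|\nabla_y \varphi|^2 \geq 1$.

Now fix $x \in \partial \Sigma$. The map $w = (v_x,\varepsilon)$ from $\Sigma$ to the Euclidean space $T_{F(x)} M \oplus \mathbb{R}$ is $1$-Lipschitz. Moreover, $\varphi = |w|$ and $\alpha_\varepsilon = -\arcsin (\langle w,\tau(x) \rangle / |w|)$. As functions of $w$, these expressions have gradients of length $1$ and $|w|^{-1}$, respectively. Thus, $|j| \leq |\nabla_y \varphi| \, |\nabla_y \alpha_\varepsilon| \leq \varphi^{-1}$.

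Finally, $(1-\cos \alpha_\varepsilon) \, j \, dy = -d_y [(\alpha_\varepsilon - \sin \alpha_\varepsilon) \, d_y \varphi]$. By Stokes' theorem,
\[\int (1-\cos \alpha_\varepsilon) \, j \, dy = \int_{y \in \partial \Sigma} (\alpha_\varepsilon - \sin \alpha_\varepsilon) \sin \beta_\varepsilon.\]
We integrate over $x \in \partial \Sigma$ and symmetrize in $x$ and $y$. This proves Lemma \ref{Jacobian}. \\

We can now complete the proof of Theorem \ref{main}. Let
\begin{align*}
R_\varepsilon &= \iint |H(x)| \, (1-t) \, c \, dx \, dy + \int_{\partial \Sigma \times \Sigma} (\cos \alpha_\varepsilon - t) \, c \\
&\quad + \int_{\partial \Sigma \times \Sigma} (1-\cos \alpha_\varepsilon) \, (c-j).
\end{align*}
By (\ref{cosine}) and Lemma \ref{Jacobian}, all three integrands are nonnegative. Moreover,
\[\iint (1-t) \, c \, d\lambda(x) \, dy = R_\varepsilon + \int_{\partial \Sigma \times \Sigma} (1-\cos \alpha_\varepsilon) \, j.\]
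Since $t,t' \leq 1$, the inequalities (\ref{cosine}) also give
\[\iint (1-t)(1-t') \, d\lambda(x) \, d\lambda(y) \geq \int_{\partial \Sigma \times \partial \Sigma} (1-\cos \alpha_\varepsilon)(1-\cos \beta_\varepsilon).\]
We insert these relations into Lemma \ref{identity}, and add the identity in Lemma \ref{Stokes}. Using Lemma \ref{positivity} and Lemma \ref{Jacobian}, we obtain
\begin{equation}
\label{key}
4 \iint (\det B)_+ \, dx \, dy + 2R_\varepsilon \leq \Lambda^2 + \int_{\partial \Sigma \times \partial \Sigma} k(\alpha_\varepsilon,\beta_\varepsilon).
\end{equation}
For each $x$, there are only finitely many points $y$ with $r(x,y)=0$. At all other points of $\partial \Sigma \times \partial \Sigma$, we have $\alpha_\varepsilon \to \alpha$ and $\beta_\varepsilon \to \beta$ as $\varepsilon \to 0$. Theorem \ref{main} now follows from (\ref{key}), Lemma \ref{concentration}, and the dominated convergence theorem.

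\section{Proof of Corollary \ref{isoperimetric}}

\begin{lemma}
\label{kernel}
We have $k(\alpha,\beta) \leq \frac{1}{3}$ for all $\alpha,\beta \in [-\frac{\pi}{2},\frac{\pi}{2}]$.
\end{lemma}

\textbf{Proof.}
There are two cases.

\textit{Case 1:} Suppose that $\alpha\beta < 0$. Then
\[k(\alpha,\beta) \leq |\sin \alpha \sin \beta| \, \Big ( \frac{\alpha}{\sin \alpha} + \frac{\beta}{\sin \beta} - 3 \Big ) \leq \pi - 3 < \frac{1}{3}.\]

\textit{Case 2:} Suppose that $\alpha\beta \geq 0$. Since $k(-\alpha,-\beta) = k(\alpha,\beta)$, we may assume that $\alpha,\beta \geq 0$. Let $p = \sin \alpha$, $q = \sin \beta$, and $z = pq$. The power series of $\arcsin p$ and of $1-\sqrt{1-p^2}$ have nonnegative coefficients. Hence,
\[\alpha - p \geq \frac{p^3}{6} + \frac{3p^5}{40}, \qquad 1-\cos \alpha \geq \frac{p^2}{2} + \frac{p^4}{8},\]
and likewise for $\beta$ and $q$. Since $p^2+q^2 \geq 2z$ and $p^4+q^4 \geq 2z^2$, it follows that
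\[(\alpha-p) \, q + (\beta-q) \, p \geq \frac{z^2}{3} + \frac{3z^3}{20}, \qquad (1-\cos \alpha)(1-\cos \beta) \geq \frac{z^2}{4} + \frac{z^3}{8}.\]
Therefore, $k(\alpha,\beta) \leq z - \frac{7}{12} \, z^2 - \frac{11}{40} \, z^3$. This polynomial is concave on $[0,1]$. At $z = \frac{3}{5}$, its value is exactly $0.3306$ and its derivative is exactly $0.003$. Thus, it is at most $0.3306 + 0.003 \cdot \frac{2}{5} < \frac{1}{3}$ on $[0,1]$. \\

The first inequality in Corollary \ref{isoperimetric}, and with it the two special cases, follows from Theorem \ref{main} and Lemma \ref{kernel}. In particular, every compact smooth domain $\Omega \subset \Sigma$ satisfies $\sqrt{3\pi \, |\Omega|} \leq |\partial \Omega| + \int_\Omega |H|$.

Suppose that $f \geq 0$ vanishes near $\partial \Sigma$. By Sard's theorem, $\Omega_s = \{f \geq s\}$ is a smooth domain for almost every $s>0$. Using Minkowski's integral inequality and the coarea formula, we obtain
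\[\sqrt{3\pi} \, \Big ( \int_\Sigma f^2 \Big )^{\frac{1}{2}} \leq \int_0^\infty \sqrt{3\pi \, |\Omega_s|} \, ds \leq \int_\Sigma (|\nabla f| + f \, |H|).\]
In general, we multiply $f$ by a nondecreasing cutoff function of the distance from $\partial \Sigma$, and let the width of the transition region tend to zero. This produces the term $\int_{\partial \Sigma} f$, and completes the proof of Corollary \ref{isoperimetric}.

\section{Proof of Theorem \ref{equality.case}}

In this section, $t$, $c$, $\alpha$, and $j$ denote the quantities of Section \ref{proof.of.main.result} with $\varepsilon=0$. They are defined wherever $r>0$, except that $j$ also requires $|\alpha| < \frac{\pi}{2}$. On these sets, they are the pointwise limits of the corresponding quantities for $\varepsilon>0$.

\begin{lemma}
\label{convex.domain}
If $\Sigma$ is isometric to a convex domain in $\mathbb{R}^2$ and $F$ is a totally geodesic embedding, then equality holds in Theorem \ref{main}.
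\end{lemma}

\textbf{Proof.}
In this case, $r$ is the Euclidean distance. For fixed $x \in \partial \Sigma$, the functions $r$ and $\alpha$ are polar coordinates centered at $x$. By convexity, the outward normal derivative of $r(x,\cdot)$ along $\partial \Sigma$ equals $\cos \beta$. Let $h$ be a smooth function of one variable. We apply the divergence theorem to $h'(\alpha) \, \nabla_y r$, and Stokes' theorem to $h(\alpha) \, d_y r$. Both are bounded near $x$, so
\[\int_{y \in \partial \Sigma} h'(\alpha) \cos \beta = \int \frac{h'(\alpha)}{r} \, dy = \int_{y \in \partial \Sigma} h(\alpha) \sin \beta.\]
Taking $h(\alpha) = \alpha$, we see that $\cos \beta - \alpha \sin \beta$ has integral zero over $\partial \Sigma \times \partial \Sigma$. By symmetry, so does $\cos \alpha - \beta \sin \alpha$. Next, we take $h(\alpha) = \sin \alpha$. For each interior point $y$, the integral $\int_{x \in \partial \Sigma} r^{-1} \cos \alpha$ is the angle subtended by $\partial \Sigma$ at $y$, which is $2\pi$. Hence,
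\[\int_{\partial \Sigma \times \partial \Sigma} \cos \alpha \cos \beta = \int_{\partial \Sigma \times \partial \Sigma} \sin \alpha \sin \beta = 2\pi \, |\Sigma|.\]
It follows that $\int_{\partial \Sigma \times \partial \Sigma} (1+k(\alpha,\beta)) = 6\pi \, |\Sigma| - 2\pi \, |\Sigma| = 4\pi \, |\Sigma|$. \\

From now on, we assume that equality holds in Theorem \ref{main}. Then (\ref{key}) and Lemma \ref{concentration} imply $R_\varepsilon \to 0$. By Fatou's lemma and continuity, the limits of the three integrands in $R_\varepsilon$ vanish wherever they are defined.

\begin{lemma}
\label{local.isometry}
The boundary $\partial \Sigma$ is nonempty. For each $x \in \partial \Sigma$, the map $v_x$ is an orientation-preserving local isometry from $\Sigma$ into the half-plane $\{v \in T_x \Sigma: \langle v,\eta(x) \rangle \leq 0\}$.
\end{lemma}

\textbf{Proof.}
Suppose that $H(x) \neq 0$ at some interior point $x$. Since $c>0$, we must have $t(x,y) = 1$ whenever $r(x,y)>0$. On the other hand, $t(x,y) \to 0$ as $y \to x$, because $N(x)$ is normal to $\Sigma$. This contradiction shows that $H=0$. By Theorem \ref{main}, $\partial \Sigma$ is nonempty.

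Now fix $x \in \partial \Sigma$. The vanishing of the second integrand gives $t = \cos \alpha$. Hence, the unit vector $\bar{\nabla}_x r$ equals $\cos \alpha \, \eta + \sin \alpha \, \tau$. In other words,
\[-v_x = r \, (\cos \alpha \, \eta(x) + \sin \alpha \, \tau(x)).\]
Thus, $v_x$ takes values in the stated half-plane. As $v_x$ is an immersion, the set where $r>0$ and $0 < |\alpha| < \frac{\pi}{2}$ is dense in $\Sigma$. On this set, the vanishing of the third integrand gives $j=c$. Since $j \leq r^{-1} \leq c$, the Jacobian determinant of $v_x$ is $rj = 1$. Since $v_x$ is $1$-Lipschitz, the assertion follows. \\

\begin{lemma}
\label{components}
Each connected component $D$ of $\Sigma$ is isometric to a convex domain in $\mathbb{R}^2$, and $F|_D$ preserves distances.
\end{lemma}

\textbf{Proof.}
By Lemma \ref{local.isometry}, $\Sigma$ is flat and $\partial \Sigma$ has nonnegative geodesic curvature at each point. Hence, shortest paths in $D$ are straight, and each map $v_x$ with $x \in \partial \Sigma$ sends them to line segments of the same length. So $v_x$ maps $D$ isometrically onto a convex domain. In particular, $r(x,y) = |v_x(y)| = d_D(x,y)$ for $x \in \partial D$ and $y \in D$. Given $y,y' \in D$, we can find $x \in \partial D$ such that $y$ lies on the segment from $x$ to $y'$. Then $r(y,y') \geq r(x,y') - r(x,y) = d_D(y,y')$. The reverse inequality is clear. \\

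It remains to show that $\Sigma$ is connected. Let $D$ be a connected component, and suppose that $F(y) \notin F(D)$ for some $y \in \Sigma$. Let $x$ be a point where $r(\cdot,y)$ attains its minimum on $\partial D$. Then $\alpha(x,y)=0$, so $v_x(y) = -r(x,y) \, \eta(x)$. Therefore, the geodesic from $F(x)$ to $F(y)$ starts out along the image of the chord of $D$ which is perpendicular to $\partial D$ at $x$. This geodesic does not end in $F(D)$, so it passes through the other endpoint of the chord. This contradicts the choice of $x$.

Thus, all components of $\Sigma$ have the same image under $F$. By Lemma \ref{local.isometry}, they induce the same orientation on it. If there are $m$ components, then the left-hand side in Theorem \ref{main} equals $4\pi m \, |D|$. By Lemma \ref{convex.domain}, the right-hand side equals $4\pi m^2 \, |D|$. Hence $m=1$, and the proof of Theorem \ref{equality.case} is complete.

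\end{document}
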